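# Beurling–Malliavin theory without regularity: the type of a measure, multipliers, and Toeplitz kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the exponential type of an arbitrary measure of polynomial growth from the smallest eigenvalues of finite Toeplitz matrices attached to dyadic intervals. The formula extends to matrix measures. We give a necessary and sufficient condition of the same local kind in the Beurling–Malliavin multiplier theorem, with no regularity assumed of the weight. We find exactly how much the addition of a given measure can increase the type. Finally, we prove a local criterion for the critical exponent of a Toeplitz kernel with an arbitrary measurable unimodular symbol.

## 1. Introduction

Let $\mathcal B_a$ be the space of entire functions of exponential type at most $a$ that are bounded on $\mathbb R$. Let $\mathcal E(a)$ be the Fourier image of $C_0^\infty(-a,a)$. A function $h$ is *Poisson summable* if $\int |h|(1+x^2)^{-1}dx<\infty$. We put $\sup\emptyset=0$ and $\inf\emptyset=\infty$.

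### 1.1. Previous results

**The type problem.** For a positive measure $\mu$ of at most polynomial growth, find
$$T(\mu)=\inf\{a:\ \mathcal E(a)\text{ is dense in }L^2(\mu)\}.$$
The problem goes back to Kolmogorov, Wiener and Krein. Borichev and Sodin [BS] asked which perturbations preserve $T$. They proved that exponentially small ones do, and that the exponential rate cannot be relaxed.

Poltoratski then characterized $T(\mu)$ in [P2], building on [P1]. His criterion asks that, for every $\mu$-integrable weight $W$, there be a "$d$-uniform" sequence with $\sum\log W(x_n)/(1+x_n^2)<\infty$. In [P3] he removed the weight when $T(\mu)<\infty$ and left the case $T(\mu)=\infty$ open. These criteria concern scalar measures and require a search over infinite sequences.

**The multiplier problem.** For $W:\mathbb R\to[0,\infty]$, find
$$R(W)=\inf\{a>0:\ W|f|\le1\text{ on }\mathbb R\text{ for some }f\in\mathcal B_a,\ f\not\equiv0\},$$
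where $0\cdot\infty=0$. Beurling and Malliavin [BM1] proved that $R(W)=0$ if $\log W$ is Lipschitz and Poisson summable. Other sufficient conditions are in [BM1, HM, V]; see the survey [BH]. The necessary and sufficient conditions known to me replace the problem by another global one, about superharmonic majorants [K], a Hilbert transform equation [HM], or Jensen measures [Kh].

**Toeplitz kernels.** Let $H^2_\pm$ be the Hardy spaces of the two half-planes. For a unimodular function $U$ put $\operatorname{Ker}[U]=\{f\in H^2_+:Uf\in H^2_-\}$. The problem is to find the infimum of those $a$ with $\operatorname{Ker}[e^{-iax}U]\neq0$.

Makarov and Poltoratski [MP] solved this for meromorphic inner $U$, and in $H^p$, $p<1/3$, for smooth $U$ with $(\arg U)'\ge -C$. They also allow $(\arg U)'\ge-C|x|^\kappa$, but then $e^{iax}$ is replaced by a factor that winds faster. Bergman [Be] gives sufficient conditions for doubling phases.

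### 1.2. New results

Let $\mathcal D$ be the set of dyadic intervals $[j2^k,(j+1)2^k)$ with $k\ge0$. An interval $I$ has centre $x_I$ and concentric dilates $KI$. Put
$$\langle I\rangle=\frac{|I|^2}{1+\operatorname{dist}(0,I)^2}.$$
A family of intervals is *short* if $\sum\langle I\rangle<\infty$, and *long* otherwise. A property holds **for most $I$** if the $I\in\mathcal D$ for which it fails form a short family. For $N:\mathcal D\to[0,\infty]$ define densities in the manner of Beurling and Malliavin:
$$D_*(N)=\sup\{d>0:N(I)\ge d|I|\text{ for most }I\},$$
$$D^*(N)=\inf\{d>0:N(I)\le d|I|\text{ for most }I\}.$$

Let $\mu$ be a positive semidefinite $r\times r$ matrix measure of at most polynomial growth. Write $\|f\|_{\mu,S}^2=\int_Sf^*d\mu\,f$ and $\|f\|_\mu=\|f\|_{\mu,\mathbb R}$. Put
$$T(\mu)=\sup\{a:\ |f(i)|\le C_a\|f\|_\mu\text{ for all }f\in\mathcal E(a)^r\}.\tag{1}$$
For $r=1$ this is the type defined above (see §3.1). For $r>1$ it is the *full-rank type*: the whole vector $f(i)$ must be controlled.

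Let $\lambda_a(I)=\lambda_a^\mu(I)$ be the smallest eigenvalue of the finite (block) Toeplitz matrix
$$\Big[\int_Ie^{2\pi i(k-j)x/|I|}\,d\mu(x)\Big]_{|j|,|k|\le a|I|/2\pi}.$$
Thus $\lambda_a(I)$ is the minimum of $\|p\|^2_{\mu,I}/\sum|c_j|^2$ over the $|I|$-periodic $p\in\mathcal B_a^r$, where the $c_j$ are the Fourier coefficients of $p$.

For $r=1$ and $A>0$, let $N_A(I)$ be the least $n\ge0$ for which there are real $x_1,\dots,x_n$ with
$$\int_I\prod_{j=1}^n\Big|\frac{2\pi(x-x_j)}{|I|}\Big|^2d\mu(x)\le e^{-A|I|}.\tag{2}$$
One may think of $N_A(I)$ as the effective number of atoms of $\mu$ in $I$.

**Theorem A (the type).**

(a) *For every $r$, $T(\mu)$ is the supremum of those $a>0$ such that, for each $\varepsilon>0$, we have $\lambda_a(I)\ge e^{-\varepsilon|I|}$ for most $I$.*

(b) *If $r=1$, then for every fixed $A>0$,*
$$T(\mu)=\sup\Big\{a>0:\sum_{I\in\mathcal D:\ \lambda_a(I)<e^{-A|I|}}\langle I\rangle<\infty\Big\}=\pi D_*(N_A).$$

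The eigenvalue formula involves no auxiliary weight, sequence or partition. Its proof does not use [P1–P3]. In §3.5 we deduce a positive answer to the question left open in [P3].

For $W:\mathbb R\to[0,\infty]$, let $N^W(I)$ be the least $n\ge0$ for which there are real $x_1,\dots,x_n$ with
$$\sup_{x\in I}\ W(x)\prod_{j=1}^n\frac{|x-x_j|}{|I|}\le e^{|I|}.$$

**Theorem B (multipliers).** *For every function $W:\mathbb R\to[0,\infty]$,*
$$R(W)=\pi D^*(N^W).$$
*In particular, $W$ admits multipliers of arbitrarily small type if and only if $D^*(N^W)=0$. For Borel $W$, the formula remains true if the suprema in both definitions are replaced by $L^p(\nu)$ norms, where $1\le p\le\infty$ and $\nu$ is any positive Borel measure.*

For a scalar measure $\nu$ of at most polynomial growth, define
$$T^*(\nu)=\inf\{a>0:\text{ for some }\varepsilon>0,\ \lambda^\nu_a(I)<e^{-\varepsilon|I|}\text{ for most }I\}.$$

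**Theorem C (perturbations).** *For scalar measures of at most polynomial growth,*
$$T(\mu+\nu)\le T(\mu)+T^*(\nu).$$
*If $0<b<T^*(\nu)$, there is a finite measure $\mu$ with continuous density such that $T(\mu)=0$ and $T(\mu+\nu)\ge b$. Hence adding $\nu$ preserves the type of every measure if and only if $T^*(\nu)=0$.*

This settles the question of Borichev and Sodin for additive perturbations.

Now let $U$ be any measurable unimodular function. Put $z_I=x_I+i|I|$, and let $Q_I$ be the open rectangle $|x-x_I|<\frac32|I|$, $|y|<2|I|$. A *local solution* over $I$ is a function $\Phi$ analytic in $Q_I\setminus\mathbb R$ such that
$$\int_{3I}|\Phi(x+iy)|^2dx\le1\quad(0<|y|<2|I|),\qquad \Phi_-=U\Phi_+\ \text{ a.e. on }3I.$$
Here $\Phi_\pm$ are the boundary values (weak $L^2$ limits) from above and below. Let $\beta(I)$ be the supremum of $\min(|\Phi(z_I)|,|\Phi(\bar z_I)|)$ over all local solutions. It depends only on the restriction of $U$ to $3I$.

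**Theorem D (Toeplitz kernels).** *We have $\operatorname{Ker}[e^{-iax}U]\ne0$ for every $a>0$ if and only if, for each $\varepsilon>0$, $\beta(I)\ge e^{-\varepsilon|I|}$ for most $I$.*

Applied to $e^{-ibx}U$, this determines the critical exponent of every symbol. The criterion is less geometric than that of [MP], but it needs no hypothesis on $U$. In §6.3 it yields a completeness theorem for arbitrary model spaces, in terms of finite Gram determinants.

As in the classical theory, these theorems locate the critical type and do not decide what happens at it.

## 2. Tools

We use three classical theorems.

**(BM1)** [BM1] If $L\ge0$ is Lipschitz and Poisson summable and $\delta>0$, there is a nonzero $E\in\mathcal B_\delta\cap L^2(\mathbb R)$ with $|E|\le e^{-L}$ on $\mathbb R$.

Such an $E$ tends to $0$ on $\mathbb R$. After dividing by a power of $z-i$, we may assume $E(i)\neq0$.

**(BM2)** [BM2, HJ] Let $\Lambda$ be a locally finite real sequence, with repetitions allowed. Suppose that every family of disjoint intervals $l$ with $\#(\Lambda\cap l)\ge d|l|$ is short. Then for each $a>\pi d$ some nonzero $f\in\mathcal B_a$ vanishes on $\Lambda$, with multiplicities.

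**(B)** Beurling's minimum principle [B]. Let $v\ge0$ be harmonic in $\mathbb C_+$ with $v(iy)=o(y)$ as $y\to\infty$, and let $\varepsilon>0$. If a hyperbolically separated sequence $z_n\to\infty$ satisfies $v(z_n)\ge\varepsilon\operatorname{Im}z_n$, then $\sum(\operatorname{Im}z_n/|z_n|)^2<\infty$. In particular, $v(z_I)<\varepsilon|I|$ for most $I$.

We also use the standard properties of a nonzero $f\in\mathcal B_a$. Bernstein's inequality holds, $\log|f|$ is Poisson summable, and $\log|f(x+iy)|$ is at most $a|y|$ plus the Poisson integral of $\log|f|$.

**Lemma 1.** *Let $\mathcal F\subset\mathcal D$ be short, and let $K,L_0\ge1$ and $c>0$.*

(a) *The intervals $I\in\mathcal D$ for which some $J\in\mathcal F$ has $|I|/K\le|J|\le K|I|$ and $\operatorname{dist}(I,J)\le K|I|$ form a short family.*

(b) *If $h\ge0$ is Poisson summable, then $\int_{KI}h<c|I|^2$ for most $I$.*

(c) *There is a 1-Lipschitz, Poisson summable $L\ge L_0$ with $L\ge2|I|$ on $3I$ for all $I\in\mathcal F$. We call $L$ a gauge for $\mathcal F$.*

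(d) *There is a short partition of $\mathbb R$ into intervals from $\mathcal D\setminus\mathcal F$.*

*Proof.* (a) All but finitely many $J\in\mathcal F$ have $\operatorname{dist}(0,J)\ge10K^2|J|$. Each such $J$ gives $O_K(1)$ intervals $I$, all with $\langle I\rangle\le C_K\langle J\rangle$. The other $J$ give finitely many.

(b) By (a) we may take $K=1$. Since $\int_{-R}^Rh=o(R^2)$, only finitely many exceptional intervals have $0$ as an endpoint; discard them. Each remaining one lies in a maximal one. The maximal ones are disjoint and satisfy $c\langle I\rangle\le4\int_Ih/(1+x^2)$. Finally, $\sum_{J\subset I}\langle J\rangle\le2\langle I\rangle$.

(c) Take $L(x)=L_0+\sup_{I\in\mathcal F}(3|I|-\operatorname{dist}(x,I))^+$. All but finitely many of these tents have integral at most $C\langle I\rangle$ against $dx/(1+x^2)$.

(d) Take the maximal $I\in\mathcal D$ with $|I|\le\inf_IL$. They partition $\mathbb R$ and form a short family by (b). None belongs to $\mathcal F$, since otherwise its parent would satisfy the same inequality. ∎

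By (b), for every $C$,
$$\text{most }I\text{ satisfy }|I|>C\log(2+|x|)\text{ for all }x\in I.\tag{3}$$
In particular, intervals of bounded length never affect shortness. We ignore them without further comment.

**Windows.** For $\delta>0$ and $s\ge s_0(\delta)$, put $\psi(x)=\big(\frac{\sin(ex/s)}{ex/s}\big)^{\lfloor\delta s/e\rfloor}$ and $\psi_{s,x_1}=\psi(\cdot-x_1)$. Then $\psi_{s,x_1}\in\mathcal B_\delta$, and on $\mathbb R$
$$|\psi_{s,x_1}|\le1=\psi_{s,x_1}(x_1),\qquad|\psi_{s,x_1}(x)|\le\frac{e^{-\delta s/3}s^2}{(x-x_1)^2}\quad\text{if }|x-x_1|\ge s.\tag{4}$$

**Lemma 2.** *Let $f\in\mathcal B_a^r$ satisfy $|f|\le1=|f(x_0)|$ on $\mathbb R$. Then*
$$\int_{\mathbb R}\frac{\log(1/|f(x)|)}{(x-x_0)^2}\,dx\le2\pi a.\tag{5}$$
*Given $\theta>0$ and $k_0\ge0$, there is $k_1=k_1(a,\theta,k_0)$ with the following property. If $x_0\in I\in\mathcal D$ and $|I|\ge2^{k_1}$, then some dyadic $J\ni x_0$ with $2^{-k_1}\le|J|/|I|\le2^{-k_0}$ satisfies*
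$$\int_{3J}\log(1/|f|)\le\theta|J|^2.\tag{6}$$

*Proof.* Replacing $f$ by $f(x_0)^*f$, we may assume $r=1$. Bernstein's inequality gives $\log|f(x_0+iy)|\ge-ay+o(y)$ as $y\downarrow0$. Hence
$$\frac y\pi\int\frac{\log(1/|f(x)|)}{(x-x_0)^2+y^2}\,dx\le2ay+o(y),$$
and (5) follows.

The sum of $|J|^{-2}\mathbf 1_{3J}(x)$ over dyadic $J\ni x_0$ is at most $6(x-x_0)^{-2}$. So $\sum_J|J|^{-2}\int_{3J}\log(1/|f|)\le12\pi a$, and any $k_1\ge k_0+12\pi a/\theta$ works. ∎

**Lemma 3.** *Let $0<a<\pi d$. There is $\theta>0$ such that, if $f\in\mathcal B_a$ satisfies $|f|\le1$ on $\mathbb R$ and (6) holds, then there are $n\le d|J|$ points $x_j\in\bar J$ with*
$$\prod_{j=1}^n\frac{|x-x_j|}{|J|}\le e^{|J|}|f(x)|,\qquad x\in J.$$

*Proof.* Put $\ell=|J|$, let $0<\eta<1/4$, and put $\rho=\eta\ell$. Let $z_1,\dots,z_n$ be the zeros of $f$ at distance less than $\eta^2\ell$ from $J$. For real $x$, Jensen's formula gives
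$$\sum_j\log^+\frac{\rho}{|x-z_j|}\le\frac{2a\rho}\pi+\log\frac1{|f(x)|}.$$
Integrate over $(1+4\eta)J$. Each term on the left contributes at least $2\rho-\pi|\operatorname{Im}z_j|$, because $\int\log|1-iy/x|\,dx=\pi|y|$. Thus
$$n(2-\pi\eta)\le\frac{2a}{\pi}(1+4\eta)\ell+\frac{\theta\ell}\eta.$$
Fix $\eta$ so small that $d\eta^2\le1/2$ and that this inequality forces $n\le d\ell$ for all small $\theta$.

Let $g(z)=f(z)/\prod((z-z_j)/\ell)$. By the maximum principle, $|g|\le e^{2a\ell}$ in the disc $|z-x_J|\le2\ell$. Given $x\in J$, condition (6) provides $x'\in J$ with $|x-x'|\le\sqrt\theta\,\ell$ and $\log|f(x')|\ge-\sqrt\theta\,\ell$. Then
$$\log|g(x')|\ge-\sqrt\theta\,\ell-n\eta^2\ge-(\sqrt\theta+\tfrac12)\ell.$$
The function $2a\ell-\log|g|$ is nonnegative and harmonic in $|z-x'|<\eta^2\ell$. For small $\theta$, Harnack's inequality gives
$$2a\ell-\log|g(x)|\le\frac{\eta^2+\sqrt\theta}{\eta^2-\sqrt\theta}\,(2a+\sqrt\theta+\tfrac12)\ell\le(2a+1)\ell.$$
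So $|g|\ge e^{-\ell}$ on $J$. Take $x_j$ to be the point of $\bar J$ nearest to $z_j$. ∎

## 3. The type of a measure

### 3.1. Normalization

Let $\mu'=c(1+x^2)^{-s}\mu$ be finite, with $s\geq0$. Fix $\phi\in\mathcal E(\delta)$ with $\phi(i)\ne0$. If $f\in\mathcal B_a^r$, then $\phi f\in\mathcal E(a+\delta)^r$ and $\|\phi f\|_\mu\le C\|f\|_{\mu'}$. Hence (1) is the same for $\mu$ and $\mu'$, and for a finite measure we may replace $\mathcal E(a)$ in (1) by $\mathcal B_a$.

For $r=1$, the Riesz–Mergelyan theorem [BS, Theorem 2.3] says that $\mathcal E(a)$ fails to be dense in $L^2(\mu)$ exactly when evaluation at $i$ is bounded on $\mathcal E(a)$ in the norm of $L^2(\mu/(1+x^2))$. So the two definitions of $T$ agree.

By (3), for every $\varepsilon>0$ and most $I$, passing to $\mu'$ changes $\lambda_a(I)$ and the integral in (2) by a factor between $e^{-\varepsilon|I|}$ and $e^{\varepsilon|I|}$. We may therefore assume $\operatorname{tr}\mu(\mathbb R)\le1$. Then $\|f\|_{\mu,S}\le\sup_S|f|$.

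### 3.2. Peaks

An *$(a,t)$-peak at $x\in\mathbb R$* is a function $f\in\mathcal B_a^r$ with
$$|f|\le1=|f(x)|\ \text{ on }\mathbb R,\qquad\|f\|_\mu\le e^{-t}.$$
Let $\mathcal P(a,c)=\mathcal P_\mu(a,c)$ be the family of $I\in\mathcal D$ such that there is an $(a,c|I|)$-peak at some point of $I$. We have $\mathcal P(a,2c)\subset\mathcal P(a,c)$, and each member of $\mathcal P(a,c)$ of length at least 2 has a half in $\mathcal P(a,2c)$. By Lemma 1(a), the shortness of $\mathcal P(a,c)$ does not depend on $c>0$. Call $a$ *tame* if these families are short.

**Proposition 4.** *If $0<a<T(\mu)$, then $a$ is tame. If $a$ is tame, then $a\le T(\mu)$.*

The first half starts with the classical argument for the Riesz–Mergelyan majorant. In the second half, the use of a multiplier to control a family of entire functions follows Koosis [K].

*Proof.* Let $a<T(\mu)$. Extend $f\mapsto f(i)$ from $\mathcal B_a^r$ to a bounded linear map $S:L^2(\mu)\to\mathbb C^r$. For $z\in\mathbb C_+$ put $q_z(x)=(x-i)/(x-z)$, and define an analytic matrix function by $\Gamma(z)\xi=S(q_z\xi)$, $\xi\in\mathbb C^r$. For $f\in\mathcal B_a^r$, the function $q_z(f-f(z))$ lies in $\mathcal B_a^r$ and vanishes at $i$. Therefore
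$$\Gamma(z)f(z)=S(q_zf).$$

We have $\Gamma(i)=\mathrm{Id}$, and $|q_z|\le3|z+i|$ on $\mathbb R$ when $\operatorname{Im}z\ge1/2$. So $(z+i)^{-r}\det\Gamma(z)$ is bounded and not identically zero in that half-plane. Hence $\log|\det\Gamma(x+i)|$ is Poisson summable. By Cramer's rule, $|f(x+i)|\le e^{h_1(x)}\|f\|_\mu$, where $h_1\ge0$ is Poisson summable and independent of $f$. The Poisson inequality in $\operatorname{Im}z<1$ now gives
$$|f(x)|\le e^{h(x)}\|f\|_\mu,\qquad h(x)=a+\frac1\pi\int\frac{h_1(t)\,dt}{1+(x-t)^2},$$
and $h$ is Poisson summable.

If $I\in\mathcal P(a,2\pi a+1)$, apply this to the corresponding peak. By (5),
$$\int_Ih\ge(2\pi a+1)|I|^2-2\pi a|I|^2=|I|^2.$$
By Lemma 1(b), $a$ is tame.

Conversely, let $a$ be tame, $0<b<a$ and $\delta=(a-b)/2$. Take a gauge $L$ for $\mathcal P(a,\delta/8)$ with $L_0$ large. By (BM1), take $E\in\mathcal B_\delta$ tending to $0$, with $|E|\le e^{-\delta L}$ and $E(i)\ne0$. We claim that
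$$f\in\mathcal B_b^r,\ \ \|f\|_\mu\le1\quad\Longrightarrow\quad|Ef|\le1\text{ on }\mathbb R.$$

Suppose instead that $M=\max|Ef|=|Ef(x_0)|>1$. Put $s=L(x_0)/2$, so that $L\ge s$ on $[x_0-s,x_0+s]$. The function $F=M^{-1}Ef\,\psi_{s,x_0}$ lies in $\mathcal B_a^r$ and satisfies $|F|\le1=|F(x_0)|$. Estimating separately on that interval and off it, we get
$$\|F\|_\mu\le e^{-\delta s}+e^{-\delta s/3}\le e^{-\delta s/4}.$$
So the dyadic $I\ni x_0$ with $s<|I|\le2s$ lies in $\mathcal P(a,\delta/8)$. Then $L(x_0)\ge2|I|>2s=L(x_0)$, a contradiction.

The claim gives $|f(i)|\le e^a|E(i)|^{-1}\|f\|_\mu$ on $\mathcal B_b^r$. Hence $b\le T(\mu)$. ∎

### 3.3. Peaks and eigenvalues

**Lemma 5.** *Given $a,\delta>0$, there are $c,\tau_0>0$ with the following property. Let $\tau_0\le\tau\le|I|$, and let $f\in\mathcal B_a^r$ satisfy $|f|\le1=|f(x_0)|$ on $\mathbb R$, with $x_0\in\bar I$ and $\|f\|_{\mu,I}\le e^{-\tau}$. Then*

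(i) *there is an $(a+\delta,c\tau)$-peak at a point of $I$;*

(ii) *$\lambda_{a+\delta}(I)\le|I|e^{-c\tau}$.*

*Proof.* Put $\theta=\min(1,\delta/6)$, and choose $\eta>0$ with $\theta\log\frac1{4\eta}>2\pi a$. By (5), on the side of $x_0$ facing the centre of $I$ there is a point $x_1$ with
$$s:=|x_1-x_0|\in[\eta\tau,\tau/4],\qquad|f(x_1)|\ge e^{-\theta s}.$$
Then $(x_1-s,x_1+s)\subset I$. Put $F=f\psi_{s,x_1}$ and $\kappa=e^{-\tau}+4e^{-\delta s/3}$. For suitable $c$ and $\tau_0$ we have $\kappa e^{\theta s}\le e^{-c\tau}$.

By (4), $\|F\|_\mu\le\kappa$. The maximum of $|F|$ is at least $e^{-\theta s}$ and is attained in $I$. Dividing $F$ by this maximum proves (i).

For (ii), let $p=\sum_{k\in\mathbb Z}F(\cdot+k|I|)$. By Poisson summation, $p$ is an $|I|$-periodic element of $\mathcal B^r_{a+\delta}$. By (4), $|p-F|\le4e^{-\delta s/3}$ on $I$. Thus $\|p\|_{\mu,I}\le\kappa$ and $|p(x_1)|\ge\frac12e^{-\theta s}$. Since $p$ has $O(|I|)$ Fourier coefficients, Cauchy–Schwarz gives $\lambda_{a+\delta}(I)\le C|I|e^{-2c\tau}$. This proves (ii) for large $\tau_0$. ∎

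Suppose $\lambda_a(I)<e^{-\varepsilon|I|}$ with $\varepsilon\le1$. Normalize a minimizing periodic $p$ by $\max|p|=1$. Then $\sum|c_j|^2\le1$, so $\|p\|_{\mu,I}\le e^{-\varepsilon|I|/2}$. Lemma 5(i) therefore gives, for large $|I|$,
$$\lambda_a(I)<e^{-\varepsilon|I|}\quad\Longrightarrow\quad I\in\mathcal P(a+\delta,c\varepsilon/2).\tag{7}$$

### 3.4. Proof of Theorem A

(a) If $a+\delta<T(\mu)$, then (7) and Proposition 4 show that $\lambda_a(I)\ge e^{-\varepsilon|I|}$ for most $I$.

If $a>T(\mu)$, then $\mathcal P(a,1)$ is long. By Lemma 5(ii) with $\tau=|I|$, its large members satisfy $\lambda_{a+\delta}(I)<e^{-c|I|/2}$. Since $\delta>0$ is arbitrary, (a) follows.

(b) Let $b>\pi d$, $\ell=|I|$ and $n\le d\ell$. For large $\ell$, the function
$$e^{-2\pi i\lfloor n/2\rfloor x/\ell}\prod_{j=1}^n\big(e^{2\pi ix/\ell}-e^{2\pi ix_j/\ell}\big)$$
lies in $\mathcal B_b$. It has a Fourier coefficient equal to 1 and is bounded by $\prod|2\pi(x-x_j)/\ell|$. Hence
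$$N_A(I)\le d|I|\quad\Longrightarrow\quad\lambda_b(I)\le e^{-A|I|}.\tag{8}$$
By (a) and (8), both expressions in (b) are at least $T(\mu)$.

Now let $T(\mu)<a<\pi d$, and take $\theta$ from Lemma 3. For each large $I\in\mathcal P(a,1)$, apply Lemma 2 to the corresponding peak to get $J\subset I$. Lemma 3 gives $n\le d|J|$ points with
$$\int_J\prod_j\Big|\frac{2\pi(x-x_j)}{|J|}\Big|^2d\mu\le(2\pi)^{2d|J|}e^{2|J|-2|I|}\le e^{-2A|J|},$$
provided $k_0$ was chosen large. By Lemma 1(a), these $J$ form a long family. On it $N_A(J)\le N_{2A}(J)\le d|J|$, and by (8), $\lambda_b(J)<e^{-A|J|}$ for any fixed $b>\pi d$ and large $|J|$. So both expressions are at most $\pi d$. ∎

### 3.5. Poltoratski's question

A sequence $\Lambda=\{x_n\}$ of distinct real points is *$d$-uniform* if there is a short partition $\{I_k\}$ of $\mathbb R$, with $|I_k|\to\infty$, such that $n_k:=\#(\Lambda\cap I_k)=d|I_k|+o(|I_k|)$ and
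$$\sum_k\frac{n_k^2\log|I_k|-\sum_{x\ne y\in\Lambda\cap I_k}\log|x-y|}{1+\operatorname{dist}(0,I_k)^2}<\infty.$$
Enumerate $\Lambda$ increasingly. Let $x_n^*$ be the closed interval centred at $x_n$ whose length is one third of the distance from $x_n$ to the rest of $\Lambda$. The following statement is posed as an open problem after Theorem 3 of [P3].

**Corollary 6.** *If $r=1$ and $T(\mu)=\infty$, then for every $d>0$ there is a $d$-uniform sequence with $\sum_n\log\mu(x_n^*)/(1+n^2)>-\infty$.*

*Proof.* We may assume $\mu(\mathbb R)\le1$. By Theorem A, Lemma 1 and (3), there is a short dyadic partition into large intervals $I$, with lengths tending to infinity, such that the second quarter $J$ of each $I$ satisfies $\lambda_{5\pi d}(J)\ge e^{-|J|}$.

Fix $I$, and put $\ell=|J|$, $n=\lfloor d|I|\rfloor\ge2$ and $\zeta_j=e^{2\pi ix_j/\ell}$. The $n\times n$ Toeplitz determinant for $J$ is at least $e^{-n\ell}$. By Heine's formula,
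$$\int_{J^n}\prod_{i<j}|\zeta_i-\zeta_j|^2\,d\mu(x_1)\cdots d\mu(x_n)\ge e^{-n\ell}.$$
Let $J_k(x)$ be the interval containing $x$ when $J$ is cut into $2^k$ equal parts. Put $V(x)=\sum_{k\ge0}4^{-k}/\mu(J_k(x))$. Then $V\ge1$ and $\int_JV\,d\mu\le2$. So for some $x_1,\dots,x_n\in J$ the integrand above is at least $2^{-n}e^{-n\ell}\prod V(x_j)$. For these points,
$$\sum_{i\ne j}\log\frac{\ell}{|x_i-x_j|}+\sum_j\log V(x_j)\le C\ell^2,\tag{9}$$
and every term on the left is nonnegative.

Let $\Lambda$ be the union of these configurations. By (9) it is $d$-uniform. The distance $d_j$ from $x_j$ to the rest of $\Lambda$ is attained in $J$. If $d_j/12<2^{-k}\ell\le d_j/6$, then $J_k(x_j)\subset x_j^*$. Hence $\mu(x_j^*)\ge(d_j/12\ell)^2/V(x_j)$. By (9), $\sum_j\log(1/\mu(x_j^*))\le C|I|^2$.

Finally, sum over the short partition. This gives the result, because far from the origin the index of a point of $\Lambda$ is comparable to the point itself. ∎

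## 4. Multipliers: proof of Theorem B

Write $\|g\|_S$ for the supremum of $W|g|$ over $S$, or for its $L^p(\nu)$ norm over $S$.

Suppose that $f\in\mathcal B_a$ is nonzero and $\|f\|_{\mathbb R}\le1$. We may assume $|f|\le1$ on $\mathbb R$. Let $\pi d>a$, and take $\theta$ from Lemma 3. Since $\log(1/|f|)$ is Poisson summable, Lemma 1(b) shows that (6) holds for most $J$. For these $J$, Lemma 3 gives $N^W(J)\le d|J|$. Thus $\pi D^*(N^W)\le R(W)$.

Conversely, let $D^*(N^W)<d<d'<a/\pi$. By Lemma 1(d), there is a short dyadic partition $\mathcal Q$ of $\mathbb R$ with $N^W(I)\le d|I|$ for all $I\in\mathcal Q$. For each $I$ take points $x_{I,j}$ as in the definition of $N^W(I)$. Moving them to the nearest points of $\bar I$ only decreases the product, so assume $x_{I,j}\in\bar I$. Let $\Lambda$ consist of all these points, with repetitions.

We check the hypothesis of (BM2) with $d'$. For an interval $l$, let $I$ be a longest member of $\mathcal Q$ whose closure meets $l$. Then $\#(\Lambda\cap l)\le d(|l|+2|I|)$. So $\#(\Lambda\cap l)\ge d'|l|$ forces $l\subset KI$, where $K=K(d,d')$. Disjoint intervals $l\subset KI$ have $\sum|l|^2\le K^2|I|^2$. Since $\mathcal Q$ is short, the hypothesis holds.

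Hence some nonzero $f\in\mathcal B_a$ with $|f|\le1$ on $\mathbb R$ vanishes on $\Lambda$. The maximum principle in the disc $|z-x_I|\le2|I|$ gives
$$|f(x)|\le e^{2a|I|}\prod_j\frac{|x-x_{I,j}|}{|I|},\qquad x\in I\in\mathcal Q.$$
Therefore $\|f\|_I\le e^{(2a+1)|I|}$.

Let $L$ be a gauge for $\mathcal Q$ and let $\delta>0$. By (BM1), there is a nonzero $E\in\mathcal B_\delta$ with $|E|\le(1+x^2)^{-1}e^{-(a+1)L}$. Then
$$\|Ef\|_{\mathbb R}\le\sum_{I\in\mathcal Q}\|Ef\|_I\le\sum_{I\in\mathcal Q}\frac1{1+\operatorname{dist}(0,I)^2}<\infty.$$
So $R(W)\le a+\delta$, which proves the reverse inequality. ∎

**Examples.** The two theorems used in the proof appear as extreme cases. If $\log W$ is Lipschitz and Poisson summable, then $N^W(I)=0$ for most $I$. If $W=\infty$ on a set $\Lambda$ and $W=0$ elsewhere, then $N^W(I)=\#(\Lambda\cap I)$.

For an intermediate case, let $W$ take arbitrary values on an $s$-separated set $X$ and vanish elsewhere. Put $n_B(I)=\#\{x\in I:W(x)>e^{B|I|}\}$. Then
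$$R(W)=\pi D^*(n_1).$$
Indeed, the $n$th divided difference of a monic polynomial $P$ of degree $n$ equals 1. So any $n+1$ points of $X$ include one where $|P|\ge n!(s/2)^n\ge|I|^ne^{-2|I|/s}$. This gives $n_{1+2/s}\le N^W\le n_1$. Since $n_B(I)$ is the sum of $n_{2B}$ over the halves of $I$, the density $D^*(n_B)$ does not depend on $B$.

## 5. Perturbations: proof of Theorem C

By (3), $T^*$ is also unchanged by the normalization of §3.1.

**The upper bound.** Assume $(\mu+\nu)(\mathbb R)\le1$. Let $a_1>T(\mu)$, $a_2>T^*(\nu)$ and $\delta>0$. By (7), there is $0<c\le\min(1,\delta/3)$ such that most $J$ belong to $\mathcal P_\nu(a_2,c)$. Put $\eta=\min(1,c/(8\pi a_2))$ and $\theta=c\eta/4$.

The family $\mathcal P_\mu(a_1,1)$ is long. By Lemmas 2 and 1(a), there is a long family of intervals $J$, each of which carries both of the following:

- an $(a_1,|J|)$-peak $f$ for $\mu$ that satisfies (6);
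- an $(a_2,c|J|)$-peak $g$ for $\nu$ at a point $x_1\in J$.

Then $\|fg\|_{\mu+\nu}\le2e^{-c|J|}$. By (6) for $f$ and (5) for $g$, the mean of $\log(1/|fg|)$ over $|x-x_1|\le\eta|J|$ is at most
$$\Big(\frac{\theta}{2\eta}+\pi a_2\eta\Big)|J|\le\frac c4|J|.$$
Choose $x_2$ in that interval with $|fg(x_2)|\ge e^{-c|J|/4}$.

By (4), the modulus of $fg\,\psi_{|J|,x_2}$ attains its maximum within distance $2|J|$ of $J$. After normalization this function is an $(a_1+a_2+\delta,\,c|J|/2)$-peak for $\mu+\nu$. By Lemma 1(a), $a_1+a_2+\delta$ is not tame for $\mu+\nu$. Proposition 4 gives $T(\mu+\nu)\le a_1+a_2+\delta$.

**Sharpness.** Assume $\nu(\mathbb R)\le1/2$, and let $b<a<T^*(\nu)$. For each $m\ge1$, the intervals with
$$\lambda_a^\nu(I)\ge e^{-2^{-m}|I|}\tag{10}$$
form a long family. For $|I|\ge2$, let $I'$ be the half of $I$ farther from $0$. Then $\operatorname{dist}(0,I')\ge|I'|$, so $\langle I'\rangle\le1$. By Lemma 1(a), we can choose finite families $\mathcal G_m$ of intervals satisfying (10), with no common members, such that $1\le\sum_{I\in\mathcal G_m}\langle I'\rangle\le2$. Define
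$$V(x)=\sup_{m,\ I\in\mathcal G_m}\operatorname{dist}(x,\mathbb R\setminus I'),\qquad d\mu=\frac{e^{-V(x)}dx}{2\pi(1+x^2)}.$$

For any $\delta>0$, the window centred at $x_{I'}$ with $s=|I'|/4$ has $\mu$-norm at most $e^{-s/2}+e^{-\delta s/3}$. The chosen intervals $I'$ form a long family, so $\delta$ is not tame for $\mu$. Thus $T(\mu)=0$.

It remains to show that $b$ is tame for $\mu+\nu$. Suppose there is a $(b,|J|)$-peak $f$ for $\mu+\nu$ at $x\in J$. By Bernstein's inequality, $|f|\ge1/2$ within distance $1/(2b)$ of $x$. Since $V$ is 1-Lipschitz, it follows that
$$2|J|\le V(x)+C\log(2+|x|).$$
By (3), apart from a short family of $J$ we have $V(x)>|J|$. Then $J\subset I'$ for some $m$ and some $I\in\mathcal G_m$.

Apply Lemma 5(ii) to $\nu$, $f$ and $I$, with $\tau=|J|$. Together with (10), it gives $c|J|\le2^{-m}|I|+\log|I|$. So $|J|\le Ch$ on $J$, where
$$h(x)=\log(2+|x|)+\sum_m2^{-m}\sum_{I\in\mathcal G_m}|I|\,\mathbf 1_{I'}(x).$$
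This function is Poisson summable. By Lemma 1(b), $b$ is tame, and so $T(\mu+\nu)\ge b$. ∎

The two additive cases considered in [BS] are the ends of this scale. If $\nu$ has a finite exponential moment, Lemma 5(ii) applied to a window centred at $x_I$ gives $T^*(\nu)=0$. If $d\nu=e^{-o(|x|)}dx$, the intervals $[2^k,2^{k+1})$ show that $T^*(\nu)=\infty$.

## 6. Toeplitz kernels

### 6.1. Necessity in Theorem D

We use a standard symmetrization.

**Lemma 7.** *If $0\ne f\in\operatorname{Ker}[U]$ and $w\in\mathbb C_+$, there is an outer $F\in H^2_+$ with $UF=\bar F$, $\|F\|_2\le2\|f\|_2$ and $|F(w)|\ge|f(w)|$.*

*Proof.* The functions $f$ and $\overline{Uf}$ have the same outer factor $O$. So $UO=\overline{\varphi O}$ for some inner $\varphi$. Take $F=\gamma^{-1/2}(1+\gamma\varphi)O$, where $|\gamma|=1$ and $\gamma\varphi(w)\ge0$. ∎

Given $\varepsilon>0$, put $a=\varepsilon/4$. Take an outer $F$ of norm 1 with $e^{-iax}UF=\bar F$. Let $\Phi$ equal $F(z)$ above the axis and $e^{iaz}\overline{F(\bar z)}$ below it. Then $e^{-2a|I|}\Phi$ is a local solution over $I$. Hence
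$$\beta(I)\ge e^{-2a|I|-v(z_I)},$$
where $v$ is the Poisson integral of $\log^+(1/|F|)$. By (B), $\beta(I)\ge e^{-\varepsilon|I|}$ for most $I$.

### 6.2. Sufficiency in Theorem D

Fix $0<\delta\le1$. We shall find $w\in\mathbb C_+$ and $C_0$ such that
$$|g_+(w)|\le C_0\|g_+-Ug_-\|_2\qquad\text{for all }g_\pm\in e^{\pm2i\delta x}H^2_\pm.\tag{11}$$

This estimate suffices. By Hahn–Banach, it gives a nonzero $F\in L^2$ with $g_+(w)=\int F(g_+-Ug_-)\,dx$. Taking $g_+=0$ shows that $e^{-2i\delta x}UF\in H^2_-$. Taking $g_-=0$ and $g_+\in e^{3i\delta x}\sin(\delta(x-w))H^2_+$ shows that
$$F_1=e^{3i\delta x}\sin(\delta(x-w))\,F\in H^2_+.$$
Hence $0\neq F_1\in\operatorname{Ker}[e^{-6i\delta x}U]$.

In the proof of (11), $c$ and $C$ denote absolute constants. We choose $\theta$ small in terms of $\delta$, then $\varepsilon$ small in terms of $\theta$, and then $L_0$ large. Let $L\ge L_0$ be a gauge for the short family $\{I:\beta(I)<e^{-\varepsilon|I|}\}$. By (BM1), take a nonzero $E\in\mathcal B_\delta$ with $|E|\le e^{-L}$.

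Suppose $\|g_+-Ug_-\|_2\le1$. Put $G=Eg_\pm$ in $\mathbb C_\pm$, and
$$u(z)=\log|G(z)|+\delta|y|,\qquad y=\operatorname{Im}z.$$
Then $u$ is subharmonic off $\mathbb R$, and $u\le C_g+\frac12\log(1/|y|)$, where $C_g$ depends on $g_\pm$. We must remove this dependence.

For real $x$ put $\rho=\rho(x)=L(x)/4$. Let $\Delta(x)$ and $\Delta'(x)$ be the discs centred at $x$ with radii $\rho$ and $\rho/20$.

**Step 1: local data.** Take the dyadic $I\ni x$ with $2\rho<\ell=|I|\le4\rho$. Since $L(x)<2\ell$, we have $\beta(I)\ge e^{-\varepsilon\ell}$. Choose a local solution $\Phi$ with $|\Phi|\ge e^{-2\varepsilon\ell}$ at $z_I$ and $\bar z_I$. Put
$$k(z)=\big|\log|\Phi(z)|\big|+\log(1+1/|y|).$$
We claim that
$$\iint_{\Delta(x)}k\le C\varepsilon\rho^3.\tag{12}$$

For $0<y_0<\ell/2$, consider the rectangle $\frac52I\times(y_0,\frac32\ell)$. The $L^2$ bounds and the mean value inequality give $|\Phi|^2\le1/\min(y,\ell/4)$ there. Using this on the top and the vertical sides, and the $L^2$ bound on the bottom, we see that $\log^+|\Phi|$ has integral at most $C$ over the boundary.

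Harmonic measure of this rectangle at $z_I$ has density at most $C/\ell$ everywhere, and at least $c/\ell$ on $2I+iy_0$. Since $\log|\Phi|$ is subharmonic,
$$\int_{2I}\big|\log|\Phi(t+iy_0)|\big|\,dt\le C\varepsilon\ell^2+C.$$
The same holds below the axis. As $\Delta(x)\subset2I\times(-\ell/2,\ell/2)$ and $L_0$ is large, (12) follows.

The function $\Phi G$ has bounded $L^1$ norms on horizontal segments of $\Delta(x)$. Its jump across the real diameter is $j=E\Phi_+(g_+-Ug_-)$. On that diameter $L\ge3\rho$, so $\|j\|_1\le e^{-3\rho}$. Subtracting the Cauchy integral of $j$ removes the jump. By Weyl's lemma we obtain a function $H$ analytic in all of $\Delta(x)$, with
$$|H-\Phi G|\le e^{-3\rho}/|y|.\tag{13}$$

**Step 2: an averaged upper bound.** Say that a real number $m$ is *admissible* if
$$\iint_{\Delta'(x)}(u-m)^+\le\theta\rho(x)^3\qquad\text{for all }x\in\mathbb R.$$
All sufficiently large $m$ are admissible.

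Let $m$ be admissible. On the two curves $|y|=\rho(\operatorname{Re}z)/40$, the sub-mean inequality in discs of radius $|y|$ gives $u\le m+C\theta|y|$. Beyond these curves $u$ is bounded above, so the maximum principle gives
$$u(z)\le m+C\theta|y|\qquad\text{whenever }|y|\ge\rho(\operatorname{Re}z)/40.\tag{14}$$
Since $\rho$ is $\frac14$-Lipschitz, the part of $\Delta(x)$ between the curves is covered by a bounded number of discs $\Delta'(x')$ with $|x'-x|\le\rho(x)$. Therefore
$$\iint_{\Delta(x)}(u-m)^+\le C\theta\rho^3.\tag{15}$$

**Step 3: if $m\ge0$ is admissible, so is $m-1$.** Fix $x$. By (13), and since $m\ge0$,
$$\log|H|\le m-\delta|y|+(u-m)^++k\qquad\text{in }\Delta(x).$$
Average this over a disc of radius $\rho/2$ centred at a point of $\Delta'(x)$. The mean of $|y|$ over such a disc is at least $2\rho/(3\pi)>\rho/5$. Since $\log|H|$ is subharmonic across the axis, (12) and (15) give
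$$\log|H|\le m-\delta\rho/5+C(\theta+\varepsilon)\rho\le m-\delta\rho/10\qquad\text{in }\Delta'(x).$$
By (13) again, $|\Phi G|\le e^{m-\delta\rho/10}(1+1/|y|)$ in $\Delta'(x)$. Hence
$$u\le m-\delta\rho/20+k\le m-1+k\qquad\text{in }\Delta'(x).$$
By (12), $m-1$ is admissible, provided $C\varepsilon\le\theta$.

Starting from a large integer and descending, we conclude that $0$ is admissible. Fix a point $w$ above the upper curve with $E(w)\neq0$. Then (14) bounds $|g_+(w)|$ independently of $g_\pm$. This proves (11) and Theorem D. ∎

### 6.3. Completeness in arbitrary model spaces

Let $\Theta$ be any inner function in $\mathbb C_+$. Let $k_w$ be the reproducing kernel of $K_a=H^2_+\ominus e^{iaz}\Theta H^2_+$. Let $Z\subset\mathbb C_+$ be a Blaschke sequence of distinct points tending to infinity. Put $w_I=x_I+10i|I|$, $Z_I=\{\zeta\in Z:|\zeta-x_I|<5|I|\}$, and
$$d_a(I)=\operatorname{dist}\big(k_{w_I},\ \operatorname{span}\{k_\zeta:\zeta\in Z_I\}\big).$$
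The square of $d_a(I)$ is a ratio of two finite Gram determinants.

**Corollary 8.** *The infimum of those $a>0$ for which $\{k_\zeta\}_{\zeta\in Z}$ is incomplete in $K_a$ equals the infimum of those $a>0$ such that, for each $\varepsilon>0$, $d_a(I)\ge e^{-\varepsilon|I|}$ for most $I$.*

*Proof.* Write the Blaschke product of $Z$ as $B=B_I\tilde B_I$, where $B_I$ has zero set $Z_I$. Put $U=e^{-iax}\bar\Theta B$. Incompleteness in $K_a$ means that $\operatorname{Ker}[U]\ne0$. Also, $d_a(I)$ is the maximum of $|f(w_I)|$ over those $f$ in the unit ball of $K_a$ that are divisible by $B_I$.

We first estimate the two factors of $B$. Let $t_\zeta=\operatorname{Re}\zeta\pm\operatorname{Im}\zeta$, with the sign chosen so that $|t_\zeta|\ge|\zeta|$. By the Blaschke condition, $v(z)=\sum_\zeta y\operatorname{Im}\zeta/|z-t_\zeta|^2$ is harmonic in $\mathbb C_+$ and $v(iy)=o(y)$. Moreover $|z-t_\zeta|\le3|z-\bar\zeta|$, and
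$$\log\Big|\frac{z-\bar\zeta}{z-\zeta}\Big|\le\frac{2y\operatorname{Im}\zeta}{|z-\zeta|^2}.$$
We have $|z_I-\bar\zeta|\le3|z-\zeta|$ in two cases: when $z=w_I$ and $\zeta\in Z_I$, and when $z\in Q_I\cap\mathbb C_+$ and $\zeta\notin Z_I$. Summing over $\zeta$, and reflecting in the second case, we get
$$|B_I(w_I)|\ge e^{-Cv(z_I)},\qquad1\le|\tilde B_I|\le e^{Cv(z_I)}\ \text{ in }Q_I\cap\mathbb C_-.\tag{16}$$
By (B), for each $\varepsilon>0$ we have $v(z_I)<\varepsilon|I|$ for most $I$.

Suppose the system is incomplete in $K_a$. By Lemma 7, $\operatorname{Ker}[U]$ contains an outer $F$ of norm 1. Then $B_IF\in K_a$, so $d_a(I)\ge|B_I(w_I)F(w_I)|$. The required lower bound follows from (16), together with Harnack's inequality and (B) for the Poisson integral of $\log^+(1/|F|)$.

Conversely, suppose $d_a(I)\ge e^{-\varepsilon|I|}$, and let $B_If$ be an extremal function. Then $f\in\operatorname{Ker}[U/\tilde B_I]$. Lemma 7 gives an outer $F$ with
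$$\|F\|_2\le2,\qquad|F(w_I)|\ge e^{-\varepsilon|I|},\qquad UF=\tilde B_I\bar F.$$
In the half-plane $y>|I|/2$, the function $F$ is zero-free and bounded by 2. So Harnack's inequality gives $|F(z_I)|\ge e^{-C\varepsilon|I|-C}$.

Let $\Phi$ equal $F(z)$ above the axis and $\tilde B_I(z)\overline{F(\bar z)}$ below it. By (16), $\frac12e^{-Cv(z_I)}\Phi$ is a local solution. Thus the hypothesis on $d_a$ implies that, for each $\varepsilon>0$, $\beta(I)\ge e^{-C\varepsilon|I|}$ for most $I$. By Theorem D, the system is incomplete in $K_{a+\delta}$ for every $\delta>0$. ∎

## References

[B] A. Beurling, *A minimum principle for positive harmonic functions*, Ann. Acad. Sci. Fenn. Ser. A I 372 (1965).

[Be] A. Bergman, *Inner approximations of doubling weights with applications to Beurling–Malliavin theory in Toeplitz kernels*, arXiv:2509.21229.

[BH] Yu. Belov, V. Havin, *The Beurling–Malliavin multiplier theorem and its analogs for the de Branges spaces*, arXiv:1309.7130.

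[BM1] A. Beurling, P. Malliavin, *On Fourier transforms of measures with compact support*, Acta Math. 107 (1962), 291–309.

[BM2] A. Beurling, P. Malliavin, *On the closure of characters and the zeros of entire functions*, Acta Math. 118 (1967), 79–93.

[BS] A. Borichev, M. Sodin, *Weighted exponential approximation and non-classical orthogonal spectral measures*, Adv. Math. 226 (2011); arXiv:1004.1795.

[HJ] V. Havin, B. Jöricke, *The Uncertainty Principle in Harmonic Analysis*, Springer, 1994.

[HM] V. Havin, J. Mashreghi, *Admissible majorants for model subspaces of $H^2$*, I and II, Canad. J. Math. 55 (2003).

[K] P. Koosis, *The Logarithmic Integral*, I and II, Cambridge University Press, 1988 and 1992.

[Kh] B. N. Khabibullin, *Dual approach to certain questions for weighted spaces of holomorphic functions*, arXiv:math/0502435.

[MP] N. Makarov, A. Poltoratski, *Beurling–Malliavin theory for Toeplitz kernels*, Invent. Math. 180 (2010); arXiv:math/0702497.

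[P1] A. Poltoratski, *Spectral gaps for sets and measures*, Acta Math. 208 (2012).

[P2] A. Poltoratski, *A problem on completeness of exponentials*, Ann. of Math. 178 (2013); arXiv:1006.1840.

[P3] A. Poltoratski, *Type alternative for Frostman measures*, arXiv:1803.00520.

[V] I. Vasilyev, *A generalization of the Beurling–Malliavin majorant theorem*, Anal. PDE 17 (2024), 3355–3369.
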